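\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\comp}{comp}
\newcommand{\LD}{\mathrm{LD}}
\newcommand{\LSQ}{\mathrm{LSQ}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\A}{\mathfrak{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Open problem}

\title{Colored vertex models and the valley version\\ of the Delta conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the valley version of the Delta conjecture of Haglund, Remmel and Wilson. We encode labelled Dyck paths in the rows of a colored vertex model for LLT polynomials, placed on a cylinder. By reordering these rows, we show that the Theta operators insert decorated valleys into a path, and we obtain a compositional refinement of the conjecture. We also prove the valley version of the Delta square conjecture of Iraci and Vanden Wyngaerd.
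\end{abstract}

\section{Introduction}

The Delta conjecture was stated in 2015 by Haglund, Remmel and Wilson \cite{HRW}. It predicts two formulas for the symmetric function $\Delta'_{e_{n-1}}e_{n+k}$. Both are sums over labelled Dyck paths with $n+k$ rows, $k$ of which are decorated. In the \emph{rise version} the decorations are placed on rises and modify the area. In the \emph{valley version} they are placed on valleys and modify the number of diagonal inversions. For $k=0$ both versions reduce to the shuffle theorem of Carlsson and Mellit \cite{CM18}.

The rise version was proved by D'Adderio and Mellit \cite{DM} and by Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS}. These proofs expand each path as an LLT polynomial. They do not apply to the valley version, whose combinatorial side is not even visibly symmetric. The valley version has been established for $q=0$ or $t=0$ \cite{GHRY,Rh} and for the hook Schur coefficients \cite{DI}. We are not aware of an earlier proof in general.

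Our main goal is to give one. Let $\LD(n,k)$ be the set of labelled Dyck paths with $n$ undecorated rows and $k$ decorated valleys, and let $\wt(\pi)=q^{\dinv(\pi)}t^{\area(\pi)}x^\pi$. All definitions are recalled in Section \ref{sec:paths}.

\begin{thm}\label{thm:valley}
For all $n\ge1$ and $k\ge0$,
\[
\Delta'_{e_{n-1}}e_{n+k}=\sum_{\pi\in\LD(n,k)}\wt(\pi).
\]
\end{thm}

In fact we prove a finer statement. The undecorated rows of $\pi$ form a Dyck path, and we write $\comp(\pi)$ for the composition of $n$ that records its returns to the diagonal.

\begin{thm}\label{thm:comp}
For every composition $\alpha$ of $n\ge 1$ and every $k\ge0$,
\[
\Theta_{e_k}\nabla C_\alpha=\sum_{\pi\in\LD(n,k),\ \comp(\pi)=\alpha}\wt(\pi).
\]
\end{thm}

Summing over the compositions with a fixed number of parts gives the touching version of the conjecture. Iraci and Vanden Wyngaerd \cite{IV22} showed that this version implies the extended valley conjecture of Qiu and Wilson \cite{QW} for $\Delta_{h_m}\Delta'_{e_{n-1}}e_{n+k}$, which therefore holds as well.

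The same method settles the conjecture of \cite{IV21} on the set $\LSQ(n,k)$ of decorated square paths. The case $k=0$ is a theorem of Sergel \cite{Se}.

\begin{thm}\label{thm:square}
For all $n\ge1$ and $k\ge0$,
\[
\frac{1-q^n}{1-q^{n+k}}\,\Delta_{e_n}\,\omega(p_{n+k})=\sum_{\pi\in\LSQ(n,k)}\wt(\pi).
\]
\end{thm}

Our approach shares its reordering of rows with the work of Corteel, Gitlin and Keating \cite{CGK} on coupled tilings of the Aztec diamond. They encode their tilings by rows of the colored vertex models of \cite{CGKM,GK}, and then reorder the rows until the partition function can be read off. With $w$ colors and interaction parameter $q$, the answer is a product of factors
\begin{equation}\label{eq:factor}
\prod_{l=0}^{w-1}(1+q^l xy).
\end{equation}
We give one color to each undecorated row of a Dyck path and reorder the rows of the resulting lattice on a cylinder. Summing out one lattice row again produces factors of the form \eqref{eq:factor}, and their terms turn out to be the decorated valleys.

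Two published results connect this lattice to Macdonald polynomials: the five-term relation of Garsia and Mellit \cite{GM}, and a formula of Carlsson and Mellit for $\nabla$ \cite{CM25}, from which they derived a second proof of the shuffle theorem. Our counts of paths (Lemmas \ref{lem:decor} and \ref{lem:schedule}) are forms of the schedule formulas of \cite{Se,HS,IV21}, and we include proofs.

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec:paths} we write decorated paths as words, and we state the results on Macdonald polynomials that we use.
\item In Section \ref{sec:vertex} we define the rows of the vertex model and derive their exchange relations.
\item In Section \ref{sec:proof} we place the rows on a cylinder and prove Theorems \ref{thm:valley} and \ref{thm:comp}.
\item Section \ref{sec:square} treats square paths, and Section \ref{sec:open} lists some open problems.
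\end{itemize}

\section{Decorated paths}\label{sec:paths}

\subsection{Dyck paths and square paths}

A \textbf{labelled square path} with $N$ rows is given by integers $a_1,\dots,a_N$ and positive integers $\ell_1,\dots,\ell_N$ such that
\[
a_1\le0\le a_N,\qquad a_{i+1}\le a_i+1,\qquad \ell_{i+1}>\ell_i\ \text{ whenever }\ a_{i+1}=a_i+1 .
\]
The corresponding lattice path goes from $(0,0)$ to $(N,N)$, and its $i$-th north step starts on the line $y=x+a_i$. It is a \textbf{Dyck path} if all $a_i\ge0$.

Row $i\ge2$ is a \textbf{contractible valley} if $a_i<a_{i-1}$, or if $a_i=a_{i-1}$ and $\ell_i>\ell_{i-1}$. Row $1$ is a contractible valley if $a_1<0$. A \textbf{decorated} path $\pi$ is a labelled path together with a set $D$ of contractible valleys. We set $x^\pi=\prod_i x_{\ell_i}$, $\area(\pi)=\sum_i(a_i-\min_ja_j)$, and
\begin{align*}
\dinv(\pi)={}&\#\{i<j:\ i\notin D,\ a_i=a_j,\ \ell_i<\ell_j\}\\
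&+\#\{i<j:\ i\notin D,\ a_i=a_j+1,\ \ell_i>\ell_j\}+\#\{i:a_i<0\}-|D|.
\end{align*}
The set $\LSQ(n,k)$ consists of the decorated square paths with $N=n+k$ and $|D|=k$, and $\LD(n,k)$ consists of the Dyck paths among them. For $\pi\in\LD(n,k)$, list the undecorated rows in order and cut the list before each row with $a_i=0$. The sizes of the pieces form the composition $\comp(\pi)$.

\subsection{Paths as words}

A \textbf{position} is a pair $p=(m,a)\in\mathbb Z\times\mathbb Z_{\ge0}$. We call $m$ its diagonal and $a$ its label. Labels are positive, except in two auxiliary positions used below. We order the positions and define a shift by
\[
(m,a)\prec(m',a')\iff m<m'\ \text{ or }\ (m=m'\text{ and }a>a'),\qquad \tau(m,a)=(m+1,a).
\]
We put $x_{(m,a)}=t^mx_a$, and we write $S_m$ for the set of positions with positive label and diagonal at least $m$.

To a path we associate the word $p_1\cdots p_N$, where $p_i=(a_i,\ell_i)$. Add the auxiliary letters $p_0=(-1,0)$ and $p_{N+1}=(0,0)$. The conditions defining a labelled square path then read
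\begin{equation}\label{eq:word}
p_{i+1}\prec\tau p_i\qquad(0\le i\le N),
\end{equation}
and row $i$ is a contractible valley if and only if $p_i\prec p_{i-1}$. The first two terms of $\dinv$ together count the pairs $1\le i<j\le N$ with $i\notin D$ and $p_j\prec p_i\prec\tau p_j$. We identify paths with words.

Let $P$ be a finite multiset of positions, with multiplicities $n_p$. We call its elements \textbf{cells}. We write $x^P=\prod_p x_p^{n_p}$ and $(q;q)_P=\prod_p(q;q)_{n_p}$, where $(u;q)_n=\prod_{l=0}^{n-1}(1-uq^l)$. Finally, we let
\[
w^+_P(p)=\#\{\text{cells }p':p\prec p'\prec\tau p\},\qquad
w^-_P(p)=\#\{\text{cells }p':\tau^{-1}p\prec p'\prec p\}.
\]

\subsection{Inserting the decorated valleys}

The \textbf{skeleton} of a decorated path is the word formed by its undecorated letters. If $p_i$ is decorated, then $p_{i+1}\prec\tau p_i\prec\tau p_{i-1}$. Hence the skeleton again satisfies \eqref{eq:word}. It is not empty, since $p_N\succ p_0$.

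\begin{lem}\label{lem:decor}
Let $c=c_1\cdots c_n$ be an undecorated square path, and let $P$ be its multiset of letters. The decorated square paths with skeleton $c$ are in bijection with the finite sets $F$ of pairs $(d,l)$, where $d$ is a position and $0\le l<w_P^+(d)$. The decorated letters are the first coordinates $d$, and
\[
\dinv(\pi)=\dinv(c)+\sum_{(d,l)\in F}l .
\]
\end{lem}

\begin{proof}
Let $c_0$ and $c_{n+1}$ be the auxiliary letters, and call the space between $c_j$ and $c_{j+1}$ the $j$-th gap. The decorated letters in this gap must satisfy $c_j\succ d_1\succ\dots\succ d_s$ and $c_{j+1}\prec\tau d_s$. So they form an arbitrary finite set of positions $d$ with
\begin{equation}\label{eq:gap}
d\prec c_j\quad\text{and}\quad c_{j+1}\prec\tau d,
\end{equation}
written in decreasing order. Placing $d$ in the $j$-th gap changes $\dinv$ by
\[
\#\{1\le i\le j:\ d\prec c_i\prec\tau d\}+\mathbf 1_{d\notin S_0}-1,
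\]
independently of the other decorated letters.

Fix $d$ and let $w=w_P^+(d)$. Call a letter \emph{low} if it is $\preceq d$, \emph{high} if it is $\succeq\tau d$, and \emph{middle} otherwise. Condition \eqref{eq:gap} says that $c_j$ is not low and $c_{j+1}$ is not high. By \eqref{eq:word}, a low letter is never followed by a high letter. A \emph{block} is one of the $w$ middle letters of $c$, together with the maximal run of high letters that follows it.

If $d\in S_0$, then $c_0$ is low and $c_{n+1}$ is not high. The allowed gaps are the ends of the $w$ blocks, and they change $\dinv$ by $0,1,\dots,w-1$.

If $d\notin S_0$, then $c_0$ is not low and $c_{n+1}$ is high. We let $c_0$ start one more block. The last of the $w+1$ blocks contains $c_{n+1}$, so the allowed gaps are the ends of the first $w$ blocks. They are preceded by $0,1,\dots,w-1$ middle letters of $c$, and they again change $\dinv$ by $0,1,\dots,w-1$.
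\end{proof}

A decorated path is a Dyck path exactly when all its letters lie in $S_0$. So, for an undecorated Dyck path $c$,
\begin{equation}\label{eq:decorGF}
\sum_{\substack{\pi\text{ Dyck}\\ \text{with skeleton }c}}z^{|D|}\wt(\pi)=q^{\dinv(c)}\,x^P\prod_{d\in S_0}(-zx_d;q)_{w_P^+(d)} .
\end{equation}
This is a product of factors of the form \eqref{eq:factor}.

\begin{example}
Take $c=(0,1)(1,3)$ and allow only the labels $1,2,3$. Then \eqref{eq:decorGF} equals $t\,x_1x_3(1+zx_1)(1+zx_2)(1+qzx_2)(1+zx_3)$. The letter $(0,2)$ may be placed after either letter of $c$, which explains the two factors involving $x_2$.
\end{example}

\subsection{Operators on symmetric functions}

Let $\Lambda$ be the ring of symmetric functions in $X=x_1+x_2+\cdots$ over $\mathbb Q(q,t)$, and let $M=(1-q)(1-t)$. Let $\tilde H_\mu$ be the modified Macdonald polynomials, and let $B_\mu=\sum q^it^j$, summed over the boxes $(i,j)$ of $\mu$ with the corner at $(0,0)$. The following operators are diagonal in the basis $\tilde H_\mu$:
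\[
\begin{array}{c|ccccc}
\text{operator}&\Delta_f&\Delta'_f&\nabla&\D(v)&\Pi\\ \hline
\text{eigenvalue}&f[B_\mu]&f[B_\mu-1]&\prod q^it^j&\prod(1-vq^it^j)&\prod_{(i,j)\ne(0,0)}(1-q^it^j)
\end{array}
\]
Thus $\D(v)=\sum_j(-v)^j\Delta_{e_j}$. We write $e_k^*=e_k[X/M]$ and
\[
\E(z)=\sum_{k\ge0}z^ke_k^*=\prod_{d\in S_0}(-zx_d;q)_\infty .
\]
For $f$ homogeneous of positive degree, the Theta operators of \cite{DIV} are defined by $\Theta_{e_k}f=\Pi(e_k^*\,\Pi^{-1}f)$, and we put $\Theta(z)=\sum_kz^k\Theta_{e_k}$. The operators of \cite{HMZ} are
\[
C_af=(-1/q)^{a-1}\,[u^a]\ f\!\left[X-\frac{1-1/q}{u}\right]\sum_{m\ge0}u^mh_m,
\qquad C_\alpha=C_{\alpha_1}\cdots C_{\alpha_r}1 .
\]
It is shown in \cite{HMZ} and \cite{DIV}, respectively, that
\begin{equation}\label{eq:known}
\sum_{\alpha\models n}C_\alpha=e_n,\qquad \Theta_{e_k}\nabla e_n=\Delta'_{e_{n-1}}e_{n+k}.
\end{equation}

We use two further results. In the first, $\E(z)$ acts by multiplication. Our $\nabla$ does not carry the sign $(-1)^{|\mu|}$ used in \cite{GM,DR}.

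\begin{thm}[Five-term relation \cite{GM}, see also \cite{DR}]\label{thm:five}
\[
\D(v)\,\E(z)\,\D(v)^{-1}=\E(z)\,\nabla\,\E(-zv)\,\nabla^{-1}.
\]
\end{thm}

In positive degree, $\D(v)/(1-v)$ specializes to $\Pi$ at $v=1$. Hence, for $f$ homogeneous of positive degree,
\begin{equation}\label{eq:theta}
\Theta(z)\nabla f=\E(z)\,\nabla\big(f\,\E(-z)\big).
\end{equation}

\begin{thm}[Carlsson and Mellit {\cite[Theorem A]{CM25}}, for the first power of $\nabla$]\label{thm:CM}
Let $Y=y_1+y_2+\cdots$. Then
\[
\nabla e_n\!\left[\frac{XY}{M}\right]=\sum_{T}\frac{q^{\mathrm{inv}(T)}}{(q;q)_T}\prod_{(p,b)\in T}x_py_b .
\]
Here $T$ runs over the multisets of $n$ pairs $(p,b)\in S_0\times\mathbb Z_{>0}$, and $(q;q)_T$ is the product of $(q;q)_j$ over the multiplicities $j$ in $T$. The statistic $\mathrm{inv}(T)$ counts the pairs of elements $(p,b),(p',b')$ of $T$ with $p\prec p'\prec\tau p$ and $b<b'$.
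\end{thm}

In \cite{CM25} the multiset $T$ is written as a sorted list of triples $(m_i,a_i,b_i)$, with $m$ decreasing and ties broken by increasing $a$ and then increasing $b$. The statistic appears there as $\sum_{i<j}\max(m_j-m_i+\mathbf 1_{a_i>a_j}+\mathbf 1_{b_i>b_j},0)$, which equals $\mathrm{inv}(T)$.

\section{Colored vertex models}\label{sec:vertex}

\subsection{Defining the rows}

For finite multisets $P$ and $Q$ of positions, set
\[
\langle P,Q\rangle=\sum_{p\in Q}w_P^+(p)=\sum_{p\in P}w_Q^-(p),
\]
where the sums are taken with multiplicity. Let $\A_n$ be the space of all formal $\mathbb Q(q)$-linear combinations of symbols $U^P$ with $|P|=n$. We make $\A=\bigoplus_n\A_n$ an associative algebra by
\[
U^PU^Q=q^{\langle P,Q\rangle}U^{P+Q},
\]
and we extend scalars to $\mathbb Q(q,t)$ when needed. Write $U_p=U^{\{p\}}$. For an undecorated Dyck path $c$ with multiset of letters $P$, we have
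\begin{equation}\label{eq:wordU}
U_{c_1}\cdots U_{c_n}=q^{\dinv(c)}U^P .
\end{equation}
For a set $S$ of positions, we define the \textbf{row}
\[
H_S(y)=\sum_{P\text{ supported on }S}\frac{y^{|P|}\,U^P}{(q;q)_P}.
\]

These are the rows of purple vertices of \cite{CGK,GK}, with $q$ as the interaction parameter. To see this, give each cell of $P$ its own color, ordered by decreasing label and then by increasing diagonal. The color of a cell $(m,a)$ is a lattice path that enters at the bottom of column $m$ and leaves at the top of column $m+1$. A purple face in the $b$-th row has a factor $y_b$ for each color that exits to the right. It has a factor $q$ for each pair in which the smaller color exits to the right and the larger color goes straight up. So two cells $p\prec p'$ interact exactly when $p'\prec\tau p$ and the path of $p'$ takes its horizontal step in a higher row. Cells at the same position contribute a $q$-multinomial coefficient. The partition function with $L$ rows is therefore $(q;q)_P$ times the coefficient of $U^P$ in $H_S(y_L)\cdots H_S(y_1)$.

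\subsection{Commuting the rows}

We start with a row followed by the inverse of a row, for which the partition function is a product.

\begin{lem}\label{lem:two}
Let
\[
R^\pm=\sum_{P\text{ supported on }S}y^{|P|}U^P\prod_p\frac{(sq^{w_P^\pm(p)};q)_{n_p}}{(q;q)_{n_p}} .
\]
Then $H_S(sy)\,R^-=H_S(y)=R^+H_S(sy)$.
\end{lem}

\begin{proof}
The coefficient of $y^{|P|}U^P$ in $H_S(sy)R^-$ is
\[
\sum_{Q\subseteq P}\ \prod_p\frac{(c_p;q)_{m_p}}{(q;q)_{m_p}}\cdot\frac{c_p^{\,n_p-m_p}}{(q;q)_{n_p-m_p}},\qquad c_p=sq^{w_Q^-(p)},
\]
where the $m_p$ are the multiplicities of $Q$. The number $c_p$ depends only on the $m_{p'}$ with $p'\prec p$. We sum over the $m_p$ from the highest position to the lowest. By the $q$-binomial theorem, each sum equals $1/(q;q)_{n_p}$, whatever the value of $c_p$. The second identity is proved in the same way, with $c_p=sq^{w_Q^+(p)}$ and starting from the lowest position.
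\end{proof}

Two cells $p\preceq p'$ \textbf{attack} each other if $p'\prec\tau p$. A multiset is \textbf{independent} if no two of its cells attack each other. In particular, an independent multiset is a set. Define $A_S(y)=H_S(y)^{-1}H_S(qy)$.

\begin{lem}\label{lem:A}
We have $A_S(y)=\sum_I(-y)^{|I|}U^I$, summed over the independent sets $I\subseteq S$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:two} with $(y,s)$ replaced by $(qy,q^{-1})$, the coefficient of $y^{|P|}U^P$ is
\[
q^{|P|}\prod_p\frac{(q^{w_P^-(p)-1};q)_{n_p}}{(q;q)_{n_p}}.
\]
If $P$ is independent, this equals $(-1)^{|P|}$. Otherwise, let $p$ be the lowest position of $P$ with $w_P^-(p)+n_p\ge2$. Any two cells counted by $w_P^-(p)$ attack each other, so $w_P^-(p)\le1$ by minimality. The factor indexed by $p$ then vanishes.
\end{proof}

The next statement is what the Yang--Baxter equation of \cite{GK} gives for two purple rows. In our setting it has a short direct proof, by the recoloring argument of Shareshian and Wachs \cite{SW}.

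\begin{prop}\label{prop:commute}
For fixed $S$, all the coefficients of the series $H_S(y)$ and $A_S(y)$ commute with one another.
\end{prop}

\begin{proof}
The product $A_S(y)A_S(y')$ is the sum of $(-y)^{|I|}(-y')^{|I'|}q^{\langle I,I'\rangle}U^{I+I'}$ over pairs of independent sets. Sort the cells of $I+I'$ and join those that attack each other. This graph is bipartite. If two cells are joined, then any cell between them is joined to both, so edges only join consecutive cells. Hence the components are paths that alternate between $I$ and $I'$. A position in $I\cap I'$ gives a component with two vertices.

Exchange $I$ and $I'$ on every component with an odd number of vertices. This is an involution that exchanges $|I|$ and $|I'|$. It preserves $\langle I,I'\rangle$, because exactly half of the edges of such a component have their upper end in $I$. So $A_S(y)A_S(y')=A_S(y')A_S(y)$. Finally, the relation $H_S(qy)=H_S(y)A_S(y)$ expresses the coefficients of $H_S$ recursively as polynomials in those of $A_S$.
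\end{proof}

\subsection{Rows of different lengths}

Rows indexed by different sets $S$ need not commute. We compare those indexed by $S_0$ and $S_1$. Write
\[
H_0=H_{S_0},\qquad A_0=A_{S_0},\qquad A=A_{S_1},\qquad B=A_0-A .
\]
An independent set has at most one cell in diagonal $0$. So $B$ collects the terms of $A_0$ with exactly one such cell.

Let $I_a\in\A_a$ be the sum of $U_{c_1}\cdots U_{c_a}$ over the undecorated Dyck paths in which only $c_1$ lies in diagonal $0$. Let $I(y)=\sum_{a\ge1}y^aI_a$.

\begin{lem}\label{lem:irr}
We have $B(y)A(y)^{-1}=-I(y)$.
\end{lem}

\begin{proof}
Let $W_S(y)$ be the sum of $y^nU_{p_1}\cdots U_{p_n}$ over all words in $S$ with $p_{i+1}\prec\tau p_i$ for $1\le i<n$. By Lemma \ref{lem:A}, $A_S(y)$ is the sum of $(-y)^nU_{p_1}\cdots U_{p_n}$ over the words with the opposite condition $p_{i+1}\succeq\tau p_i$. In the product $A_S(y)W_S(y)$, moving the boundary between the two words by one letter is a sign-reversing involution, as in \cite{CSV}. So $A_SW_S=1$.

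A letter in diagonal $0$ may follow any letter of $S_0$. Cutting a word before each such letter gives $W_{S_0}=W_{S_1}(1-I)^{-1}$. Hence $A_0A^{-1}=1-I$.
\end{proof}

The exchange relation that we need has the form familiar from the algebraic Bethe ansatz.

\begin{lem}\label{lem:exchange}
We have
\begin{equation}\label{eq:exchange}
(1-q)\,y\,A(y)B(y')+q(y'-y)\,B(y)A(y')=(y'-qy)\,A(y')B(y).
\end{equation}
\end{lem}

\begin{proof}
Add the auxiliary position $o=(-1,0)$ and let $S=S_0\cup\{o\}$. The position $o$ attacks exactly those positions of $S_0$ that lie in diagonal $0$. Therefore
\[
A_S(y)=A(y)+B(y)-yU_oA(y),\qquad A(y)U_o=U_oA(y),\qquad B(y)U_o=qU_oB(y).
\]
By Proposition \ref{prop:commute}, $A_S(y)$ commutes with $A_S(y')$. We extract the terms with one cell in diagonal $0$ and with zero or one cell at $o$. This gives
\begin{align*}
A(y)B(y')+B(y)A(y')&=A(y')B(y)+B(y')A(y),\\
y\,A(y)B(y')+qy'\,B(y)A(y')&=y'A(y')B(y)+qy\,B(y')A(y).
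\end{align*}
Now subtract $qy$ times the first equation from the second.
\end{proof}

\begin{prop}\label{prop:J}
Let $J(y)=A(y)^{-1}B(y)$ and $\rho(u)=(1-u)/(1-u/q)$. Then
\begin{align}
J(y)&=-\sum_{a\ge1}q^{a-1}y^aI_a,\label{eq:J1}\\
\rho(y'/y)\,A(y')^{-1}J(y)A(y')&=J(y)+\frac{1-q}{q-y'/y}\,J(y'),\label{eq:J2}
\end{align}
where the rational functions are expanded in powers of $y'/y$.
\end{prop}

\begin{proof}
Setting $y'=qy$ in \eqref{eq:exchange} gives $A(y)B(qy)=qB(y)A(qy)$. So $qJ(y)=B(qy)A(qy)^{-1}$, and \eqref{eq:J1} follows from Lemma \ref{lem:irr}. For \eqref{eq:J2}, multiply \eqref{eq:exchange} on the left by $A(y)^{-1}A(y')^{-1}$ to get
\[
(1-q)\,y\,J(y')+q(y'-y)\,A(y')^{-1}J(y)A(y')=(y'-qy)\,J(y),
\]
and divide by $y'-qy$.
\end{proof}

\section{Decorated paths and vertex models}\label{sec:proof}

\subsection{The partition function on a cylinder}

On the elements of $\A$ supported on $S_0$, we define linear maps by
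\[
\ev(U^P)=x^P,\qquad \ev_z(U^P)=x^P\prod_{d\in S_0}(-zx_d;q)_{w_P^+(d)} .
\]
The infinite sums converge as formal series, since only finitely many $P$ contribute to a given monomial in $t$ and the $x_a$.

The shift $\tau$ acts on $\A$ as an algebra automorphism. The conditions $p'\prec\tau p\prec\tau p'$ and $p\prec p'\prec\tau p$ are equivalent, so $\langle\tau Q,P\rangle=\langle P,Q\rangle$. It follows that
\begin{equation}\label{eq:trace}
\ev\big(\tau(b)\,c\big)=t^{\,j}\ev(c\,b)\qquad\text{for }b\in\A_j .
\end{equation}
In other words, the rows lie on a cylinder. A row can be carried from the bottom of the lattice to the top, and it moves by one column in the process.

Next we sum out the bottom row. By Euler's identity $\sum_mu^m/(q;q)_m=1/(u;q)_\infty$,
\[
\ev\big(U^PH_0(-z)\big)=x^P\prod_{d\in S_0}\frac1{(-zx_dq^{w_P^+(d)};q)_\infty}.
\]
Multiplying by $\E(z)$ turns each infinite product into a finite one, so
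\begin{equation}\label{eq:evz}
\E(z)\,\ev\big(c\,H_0(-z)\big)=\ev_z(c).
\end{equation}

The $e_k^*$ generate $\Lambda$ freely. By Proposition \ref{prop:commute}, there is a ring homomorphism $\varphi:\Lambda\to\A$ with $\varphi(\E(y))=H_0(y)$. Theorem \ref{thm:CM} says that
\[
\nabla\big(\E(y_1)\cdots\E(y_L)\big)=\ev\big(H_0(y_L)\cdots H_0(y_1)\big)
\]
for all $L$. Hence $\nabla=\ev\circ\,\varphi$, and \eqref{eq:evz} gives
\begin{equation}\label{eq:master}
\E(z)\,\nabla\big(f\,\E(-z)\big)=\ev_z(\varphi(f))\qquad\text{for all }f\in\Lambda .
\end{equation}

The coefficients of $\varphi(f)$ may involve $t$. We now use the cylinder to remove this dependence. Let $\h(y)=\sum_n(-y)^nh_n$. There is a unique linear map $\iota:\Lambda\to\A$ such that, for all $L$,
\[
\iota\big(\h(y_1)\cdots\h(y_L)\big)=\prod_{b=1}^LA(y_b)^{-1}\ \prod_{b=1}^LA_0(y_b).
\]
Indeed, the $h_\lambda$ form a basis of $\Lambda$, and the right-hand side is symmetric in the $y_b$ and compatible with setting $y_L=0$.

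\begin{prop}\label{prop:master}
For $f$ homogeneous of positive degree, we have
\[
\Theta(z)\nabla f=\ev_z(\varphi(f))=\ev_z(\iota(f)).
\]
\end{prop}

\begin{proof}
The first equality follows from \eqref{eq:theta} and \eqref{eq:master}. The product formula for $\E$ gives
\[
\h(y)=\prod_a\frac1{1+yx_a}=\frac{\E(qy)}{\E(y)}\cdot\frac{\E(ty)}{\E(qty)},
\]
so $\varphi(\h(y))=A_0(y)A_0(ty)^{-1}$. Let $F=\h(y_1)\cdots\h(y_L)$. We commute the rows $A_0(ty_b)^{-1}$ past $H_0(-z)$, and then carry them around the cylinder using \eqref{eq:trace}. Since $\tau(A_0(y))=A(y)$, we obtain
\begin{align*}
\ev\big(\varphi(F)H_0(-z)\big)&=\ev\Big(\prod_bA_0(y_b)\cdot H_0(-z)\cdot\prod_bA_0(ty_b)^{-1}\Big)\\
&=\ev\Big(\prod_bA(y_b)^{-1}\cdot\prod_bA_0(y_b)\cdot H_0(-z)\Big)=\ev\big(\iota(F)H_0(-z)\big).
\end{align*}
Now apply \eqref{eq:evz}. The coefficients of the series $F$ span $\Lambda$, which proves the second equality.
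\end{proof}

\subsection{Relating the rows to Dyck paths}

\begin{prop}\label{prop:C}
For all $a\ge1$ and $f\in\Lambda$, we have $\iota(C_af)=I_a\,\iota(f)$.
\end{prop}

\begin{proof}
It is enough to treat $F=\h(y_1)\cdots\h(y_L)$. We work with power series in the $y_b$ whose coefficients are Laurent series in $y$, and we write $[\,\cdot\,]_+$ for the part with positive powers of $y$. Substituting $u=-y$ in the definition of $C_a$ gives
\begin{equation}\label{eq:Cgen}
-\sum_{a\ge1}q^{a-1}y^a\,C_aF=\Big[\prod_b\rho(y_b/y)\cdot\h(y)F\Big]_+ .
\end{equation}
Put $\mathbf A=\prod_bA(y_b)$. Since $A(y)^{-1}A_0(y)=1+J(y)$, we have
\[
\iota\big(\h(y)F\big)=\mathbf A^{-1}\big(1+J(y)\big)\mathbf A\cdot\iota(F).
\]
Consider the series $G$ with $[G]_+=J(y)$. The series $1+J(y)$ is one of them. By \eqref{eq:J2}, this class is preserved by each of the maps
\[
G\longmapsto\rho(y_b/y)\,A(y_b)^{-1}\,G\,A(y_b),
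\]
because $\rho(y_b/y)$ contains no positive power of $y$. Applying these maps for $b=1,\dots,L$, we find that $\iota$ sends the right-hand side of \eqref{eq:Cgen} to $J(y)\,\iota(F)$. We conclude by \eqref{eq:J1}.
\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorems \ref{thm:valley} and \ref{thm:comp}]
By Proposition \ref{prop:C}, $\iota(C_\alpha)=I_{\alpha_1}\cdots I_{\alpha_r}$. This is the sum of $U_{c_1}\cdots U_{c_n}$ over the undecorated Dyck paths $c$ with $\comp(c)=\alpha$. Combining Proposition \ref{prop:master} with \eqref{eq:wordU} and \eqref{eq:decorGF}, we get
\[
\Theta(z)\nabla C_\alpha=\sum_{\comp(c)=\alpha}\ev_z(U_{c_1}\cdots U_{c_n})=\sum_{k\ge0}z^k\sum_{\pi\in\LD(n,k),\ \comp(\pi)=\alpha}\wt(\pi).
\]
This is Theorem \ref{thm:comp}. Summing over $\alpha$ and using \eqref{eq:known} gives Theorem \ref{thm:valley}.
\end{proof}

\section{The case of square paths}\label{sec:square}

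For square paths we use the map $\varphi$ instead of $\iota$, because its coefficients are invariant under the shift $\tau$. Let
\[
\psi_n=\frac{\omega(p_n)}{(1-q^n)(1-t^n)},\qquad\text{so that}\qquad
\sum_{n\ge1}y^n\psi_n=\lim_{s\to1}\frac{1}{1-s}\left(\frac{\E(y)}{\E(sy)}-1\right).
\]
By Proposition \ref{prop:commute}, the series $R^+$ and $R^-$ of Lemma \ref{lem:two} are equal. So for every nonempty $P$, the expression
\begin{equation}\label{eq:kappa}
\kappa(P)=\lim_{s\to1}\frac1{1-s}\prod_p\frac{(sq^{w_P^\pm(p)};q)_{n_p}}{(q;q)_{n_p}}
\end{equation}
does not depend on the choice of sign. Moreover $\kappa(\tau P)=\kappa(P)$, and
\begin{equation}\label{eq:phipsi}
\varphi(\psi_n)=\sum_{|P|=n}\kappa(P)\,U^P,
\end{equation}
where $P$ is supported on $S_0$.

\begin{lem}\label{lem:schedule}
Let $P$ be a nonempty multiset with $r$ cells in diagonal $0$ and $\nu$ cells in negative diagonals. The sum of $q^{\dinv(c)}$ over the undecorated square paths $c$ with multiset of letters $P$ equals $q^\nu(1-q^r)\,\kappa(P)$.
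\end{lem}

\begin{proof}
Every square path has a letter in diagonal $0$, so we may assume $r\ge1$. We will use the fact that distributing $n_p$ equal letters among slots of weights $1,q,\dots,q^{w-1}$ has generating function $(q^w;q)_{n_p}/(q;q)_{n_p}$.

We first insert the positions of $P$ that lie in $S_0$, from the lowest to the highest. Deleting all copies of the highest letter $p$ from a Dyck path leaves a Dyck path or the empty word. Conversely, copies of $p$ can be inserted directly after any letter strictly between $\tau^{-1}p$ and $p$. If $p$ is in diagonal $0$, they can also be inserted at the front. Each copy increases $\dinv$ by the number of such letters to its right. So diagonal $0$ contributes $(q;q)_r/\prod_p(q;q)_{n_p}$ in total, with the product over its positions. Each position $p\in S_1$ contributes $(q^{w_P^-(p)};q)_{n_p}/(q;q)_{n_p}$.

We then insert the positions in negative diagonals, from the highest to the lowest. Deleting all copies of the lowest letter $p$ preserves \eqref{eq:word}. Conversely, copies of $p$ can be inserted directly before any letter strictly between $p$ and $\tau p$. Each copy increases $\dinv$ by one plus the number of such letters to its left. So $p$ contributes $q^{n_p}(q^{w_P^+(p)};q)_{n_p}/(q;q)_{n_p}$.

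Let $P'$ be the part of $P$ outside $S_1$. By \eqref{eq:kappa} with the sign $+$, the contributions of the positions of $P'$ multiply to $q^\nu(1-q^r)\kappa(P')$. By \eqref{eq:kappa} with the sign $-$, multiplying $\kappa(P')$ by the contributions of the positions in $S_1$ gives $\kappa(P)$.
\end{proof}

\begin{lem}\label{lem:sqalg}
We have $\Theta_{e_k}\nabla\psi_n=\Delta_{e_n}\psi_{n+k}$.
\end{lem}

\begin{proof}
This identity appears in \cite{DIV} with a different normalization, and it follows quickly from the above. Applying Theorem \ref{thm:five} to $1$ gives $\D(v)\E(z)=\E(z)\cdot\nabla\E(-zv)$. The coefficient of $z^{n+k}(-v)^n$ yields $\Delta_{e_n}e^*_{n+k}=e_k^*\,\nabla e_n^*$.

Since $\nabla\E(y)=\ev(H_0(y))=1/\E(-y)$, we also have $\D(v)\E(z)=\E(z)/\E(zv)$. Dividing the terms of positive degree by $1-v$ and setting $v=1$ gives $\Pi e_n^*=\psi_n$. Therefore
\[
\Theta_{e_k}\nabla\psi_n=\Pi(e_k^*\,\nabla e_n^*)=\Pi\Delta_{e_n}e_{n+k}^*=\Delta_{e_n}\psi_{n+k}.\qedhere
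\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
Consider the pairs $(P,F)$, where $P$ is a multiset of $n$ positions and $F$ is a set of $k$ pairs $(d,l)$ with $0\le l<w_P^+(d)$. Give such a pair the weight
\[
\kappa(P)\,x^P\prod_{(d,l)\in F}q^lx_d .
\]
The shift $\tau$ acts freely on these pairs and multiplies the weight by $t^{n+k}$. Each orbit contains exactly one pair whose lowest diagonal, taken over both $P$ and $F$, is $0$. Let $Z$ be the total weight of these representatives.

By Proposition \ref{prop:master} and \eqref{eq:phipsi}, $\Theta_{e_k}\nabla\psi_n$ is the total weight of the pairs supported on $S_0$. Hence
\[
\Theta_{e_k}\nabla\psi_n=\frac{Z}{1-t^{n+k}} .
\]

On the other hand, by Lemmas \ref{lem:decor} and \ref{lem:schedule}, the square paths associated with $(P,F)$ have total weight $q^\nu(1-q^r)$ times the weight of the representative of its orbit. This is because the area is measured from the lowest diagonal. Along an orbit, the sum of $q^\nu-q^{\nu+r}$ telescopes to $1-q^n$. So, by Lemma \ref{lem:sqalg},
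\[
\sum_{\pi\in\LSQ(n,k)}\wt(\pi)=(1-q^n)Z=(1-q^n)(1-t^{n+k})\,\Delta_{e_n}\psi_{n+k}=\frac{1-q^n}{1-q^{n+k}}\,\Delta_{e_n}\omega(p_{n+k}).\qedhere
\]
\end{proof}

\section{Conclusion and open questions}\label{sec:open}

We end with three questions that our method does not answer.

\begin{problem}
Theorem \ref{thm:comp} and the compositional Delta theorem of \cite{DM} express $\Theta_{e_k}\nabla C_\alpha$ as a sum over valley-decorated paths and over rise-decorated paths, respectively. Find a weight-preserving bijection between the two.
\end{problem}

\begin{problem}
Find a $\dinv$ statistic for paths with both decorated rises and decorated valleys that computes $\Theta_{e_l}\Theta_{e_k}\nabla e_n$. A formula at $q=1$ was proposed in \cite{DIV}, and the case $t=0$ is treated in \cite{INV}. Proposition \ref{prop:master} applies to every $f$, but we have no positive description of $\iota(\nabla^{-1}\Theta_{e_k}\nabla e_n)$.
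\end{problem}

\begin{problem}
The conjecture proved in Theorem \ref{thm:square} has an extension in \cite{IV21} that involves $\Delta_{h_m}$ and allows the label $0$. Can it be obtained from the vertex model?
\end{problem}

\end{document}
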